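\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{background}[theorem]{Background and Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Compactness of isospectral sets of almost Euclidean metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spectral geometry, isospectral sets, heat invariants, Reifenberg condition}
\subjclass[2020]{Primary 58J53; Secondary 53C23, 53C24}

\begin{document}

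\begin{abstract}
We show that, in every dimension, a family of isospectral closed Riemannian manifolds is precompact in the $C^\infty$ topology if and only if its small balls are uniformly close to Euclidean balls in the Gromov--Hausdorff sense. No bound on the curvature is assumed. It follows that round spheres, flat manifolds and hyperbolic manifolds are determined by their spectra among all metrics close to them in the Lipschitz sense. We also show that the spectra of these manifolds force constant curvature under an almost sharp lower bound on the Ricci curvature.
\end{abstract}

\maketitle

\section*{Introduction}

How large can a set of mutually isospectral closed Riemannian manifolds be? It need not be finite, even near the most symmetric metrics. Gordon \cite{G} constructed continuous isospectral deformations on $S^n$, $n\geq 8$, arbitrarily close to the round metric, and Schueth \cite{Sc} lowered the dimension to seven. It is an old problem whether isospectral sets are nevertheless always compact. The answer is yes in dimension two \cite{OPS} and, by a recent preprint \cite{LWZ}, in dimension three. In higher dimensions, the compactness theorems known to us all assume some control of the curvature. We show here that control of the distance function alone is enough.

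All manifolds will be closed and connected, of dimension $n\geq 2$. We say that $M$ is \emph{$(\epsilon,r_0)$-Reifenberg} if, for every $x\in M$ and every $r\leq r_0$, the ball $B(x,r)$ is within pointed Gromov--Hausdorff distance $\epsilon r$ of the ball of radius $r$ in $\R^n$. A sequence $(M_i,g_i)$ \emph{converges smoothly} to $(M,g)$ if $\phi_i^*g_i\to g$ in $C^\infty$ for some diffeomorphisms $\phi_i:M\to M_i$. A family is \emph{precompact} if every sequence in it has a smoothly convergent subsequence. Our main result is the following (see also Corollary \ref{cor:compact} and Remark \ref{rem:sharp}).

\begin{thmA}
For each $n$ there is a constant $\epsilon_n>0$ with the following property. A family of mutually isospectral $n$-manifolds is precompact if and only if there exists $r_0>0$ such that all its members are $(\epsilon_n,r_0)$-Reifenberg.
\end{thmA}

The Reifenberg condition involves no derivatives of the metric. It holds, for instance, throughout a $C^0$ neighborhood of any given metric, although such a neighborhood contains metrics with arbitrarily large curvature of both signs. In particular, if isospectral metrics converge uniformly, then they converge smoothly after composition with diffeomorphisms.

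Gordon's deformations come arbitrarily close to the round metric. Our second theorem limits the manifolds that can share the spectrum of the round metric itself, or of another metric of constant curvature.

\begin{thmB}
Let $M_0$ be a round sphere, a flat manifold or a hyperbolic manifold, of curvature $\kappa$. There exists $\epsilon>0$ such that the following hold for every manifold $M$ isospectral to $M_0$.

\textup{(i)} If $M$ is $(1+\epsilon)$-bi-Lipschitz homeomorphic to $M_0$, then $M$ is isometric to $M_0$.

\textup{(ii)} If $\Ric_M\geq (n-1)(\kappa-\epsilon)$, then $M$ has constant curvature $\kappa$.
\end{thmB}

In (ii), $M$ is not assumed to be close to $M_0$, or even homeomorphic to it. The proof uses an inequality which holds without any hypothesis beyond isospectrality: the average volume of the balls in $M$ is at least the volume of the corresponding balls in $M_0$ (Theorem \ref{thm:volume}). For example, a manifold isospectral to the unit sphere has mean distance at most $\pi/2$, with equality only if it is the unit sphere (Corollary \ref{cor:mean}).

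These theorems stop short of the two problems that motivate them. We do not prove that every isospectral family in dimension $n\geq 4$ satisfies the Reifenberg condition; Theorem A reduces the compactness problem to that statement. Nor do we prove that the round sphere is determined by its spectrum among all manifolds when $n\geq 7$.

The method of extracting Sobolev bounds for the curvature from the leading terms of the heat invariants was used for surfaces by Osgood, Phillips and Sarnak \cite{OPS}. It was developed in higher dimensions by Brooks, Perry and Petersen \cite{BPP1,BPP2}, using the formula of Gilkey \cite{Gi,BGO}. In dimension three, Anderson \cite{A2} proved compactness under a lower bound on the length of closed geodesics, and Li, Wu and Zhou \cite{LWZ} derive that bound from the spectrum. In arbitrary dimension, compactness was proved under bounds on the sectional curvature; see \cite{BPP1} and Zhou \cite{Z}. A curvature hypothesis is needed in these arguments to dominate the lower order terms of the heat invariants. We show instead that the Reifenberg condition makes those terms small in comparison with the leading one.

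As for constant curvature, Tanno \cite{T1} showed that round spheres of dimension at most six are determined by their spectra. The metrics in Theorem B are spectrally isolated in the $C^\infty$ topology by theorems of Tanno \cite{T2}, Kuwabara \cite{K} and Sharafutdinov \cite{Sh}, and we use these results. Whether a flat torus can be isospectral to a non-flat manifold is listed as open in \cite{GSS}. Theorem B(ii) shows that such a manifold cannot have almost nonnegative Ricci curvature.

The paper is organized as follows. In \S1 we bound the derivatives of the curvature by a heat invariant and one integral of the undifferentiated curvature. In \S2 we use the Reifenberg condition to absorb that integral, and we prove Theorem A. In \S3 we prove the volume inequality and Theorem B.

\section{Heat invariants and curvature integrals}

\begin{background}\label{not:heat}
Let $\Delta\geq 0$ be the Laplacian of $M$. Denote by $R$, $\Ric$ and $S$ the curvature tensor, the Ricci tensor and the scalar curvature. The heat invariants $a_k$ are defined by
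\[
\tr e^{-t\Delta}\sim(4\pi t)^{-n/2}\sum_{k\geq0}a_kt^k .
\]
They depend only on the spectrum. The first three are
\begin{equation}\label{eq:low}
a_0=\vol(M),\quad a_1=\frac16\int S,\quad
a_2=\frac1{360}\int\bigl(2|R|^2-2|\Ric|^2+5S^2\bigr).
\end{equation}

Fix $k\geq 3$. By a \emph{remainder} we mean the integral over $M$ of a universal linear combination of complete contractions of tensors
\begin{equation}\label{eq:monomial}
\nabla^{j_1}R\otimes\dots\otimes\nabla^{j_l}R,\qquad l\geq3,\quad \sum_s(j_s+2)=2k .
\end{equation}
By \cite{Gi,BGO}, there are constants $b_k,c_k>0$ such that
\begin{equation}\label{eq:gilkey}
(-1)^ka_k=\int\bigl(b_k|\nabla^{k-2}\Ric|^2+c_k|\nabla^{k-2}S|^2\bigr)+\text{a remainder}.
\end{equation}

We also need Hamilton's interpolation inequality \cite[Theorem 12.1]{H}. For any tensor $T$, and for exponents with $1/p+1/q=1/r$ and $r\geq1$,
\begin{equation}\label{eq:hamilton}
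\|\nabla T\|_{2r}^2\leq(2r-2+n)\,\|\nabla^2T\|_p\,\|T\|_q .
\end{equation}
It is important that the constant does not depend on the metric.
\end{background}

\begin{proposition}\label{prop:heat}
Let $k\geq3$, and for $0\leq j\leq k-2$ put
\[
I_j=\int_M|\nabla^jR|^{2k/(j+2)} .
\]
Then $I_j\leq C\,(|a_k|+I_0)$, where $C$ depends only on $n$ and $k$.
\end{proposition}

\begin{proof}
Constants $C$ in this proof depend only on $n$ and $k$. Put $f_j=\|\nabla^jR\|_{2k/(j+2)}$. For $1\leq j\leq k-3$, apply \eqref{eq:hamilton} with $T=\nabla^{j-1}R$ and $r=k/(j+2)$. This gives $f_j^2\leq Cf_{j-1}f_{j+1}$, and hence
\[
f_j\leq Cf_0^{\,1-j/(k-2)}f_{k-2}^{\,j/(k-2)} .
\]
Equivalently,
\[
I_j\leq C\,I_0^{1-\vartheta_j}I_{k-2}^{\vartheta_j},\qquad
\vartheta_j=\frac{jk}{(j+2)(k-2)} .
\]
Since $\vartheta_j<1$ for $j\leq k-3$, Young's inequality shows that for every $\eta>0$
\begin{equation}\label{eq:absorb}
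I_j\leq\eta\,I_{k-2}+C_\eta\,I_0\qquad(0\leq j\leq k-3).
\end{equation}

Next consider a remainder. In \eqref{eq:monomial} we have $\sum j_s\leq2k-6$. Thus if one of the $j_s$ is at least $k-2$, the others have sum at most $k-4$. By repeated integration by parts we may therefore arrange that every $j_s$ is at most $k-3$. Since $\sum(j_s+2)/2k=1$, we have
\[
\prod_s|\nabla^{j_s}R|\leq\sum_s|\nabla^{j_s}R|^{2k/(j_s+2)} .
\]
So the absolute value of a remainder is at most $C\sum_{j\leq k-3}I_j$.

By the second Bianchi identity, $\nabla^*\nabla R$ is the sum of an expression linear in $\nabla^2\Ric$ and an expression quadratic in $R$. Integrate by parts in $I_{k-2}=\int|\nabla^{k-2}R|^2$, commute derivatives, substitute this identity, and integrate by parts once more. Up to a remainder, the result is the integral of a combination of contractions of $\nabla^{k-2}R\otimes\nabla^{k-2}\Ric$. The Cauchy--Schwarz inequality and \eqref{eq:gilkey} now give
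\[
I_{k-2}\leq C\int|\nabla^{k-2}\Ric|^2+C\sum_{j\leq k-3}I_j
\leq C|a_k|+C\sum_{j\leq k-3}I_j .
\]
Taking $\eta$ small in \eqref{eq:absorb}, we obtain $I_{k-2}\leq C(|a_k|+I_0)$. The remaining cases follow from \eqref{eq:absorb}.
\end{proof}

\section{The compactness theorem}

By Proposition \ref{prop:heat}, it is enough to bound $I_0$ for one large value of $k$. We will show that on a Reifenberg manifold $I_0$ is at most the volume plus a small multiple of $I_1$. The reason is that curvature which is large at a point, but invisible in the distance function, must oscillate rapidly.

\begin{background}\label{not:reif}
Let $\omega_n$ be the volume of the unit ball in $\R^n$. We use the following local form of Colding's theorem \cite{Co,CC}. For each $\eta>0$ there is $\delta=\delta(n,\eta)>0$ such that, if $\Ric\geq-\delta r^{-2}$ on $B(x,2r)$, then:

(a) if $B(x,r)$ is within Gromov--Hausdorff distance $\delta r$ of the Euclidean ball of radius $r$, then $\vol B(x,r)\geq(1-\eta)\omega_nr^n$;

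(b) if $\vol B(x,r)\geq(1-\delta)\omega_nr^n$, then $B(x,r)$ is within pointed Gromov--Hausdorff distance $\eta r$ of the Euclidean ball of radius $r$.

Combine (a), at a small fixed multiple of the scale $\rho$, with the injectivity radius estimate of \cite[Theorem 4.3]{CGT}. We obtain constants $\epsilon_0\leq1/100$ and $i_0>0$, depending only on $n$, with the following property:

(c) if $M$ is $(\epsilon_0,\rho)$-Reifenberg and $|R|\leq4\rho^{-2}$ on $B(y,\rho)$, then the injectivity radius is at least $i_0\rho$ at every point of $B(y,\rho/2)$.

Finally, comparison with a Euclidean ball shows:

(d) if $M$ is $(\epsilon_0,4s)$-Reifenberg, then the number of points at mutual distance at least $s/2$ in a ball of radius $4s$ is bounded in terms of $n$.
\end{background}

From now on we take $k=2n$ and $p=2k/3=4n/3$. Thus $p>n$, and
\[
I_0=\int|R|^{2n},\qquad I_1=\int|\nabla R|^p .
\]

\begin{lemma}\label{lem:local}
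For each $\Lambda>0$ there is $\epsilon=\epsilon(n,\Lambda)\in(0,\epsilon_0]$ with the following property. Suppose that $M$ is $(\epsilon,\rho)$-Reifenberg, that $|R|(y)=\rho^{-2}$, and that $|R|\leq4\rho^{-2}$ on $B(y,\rho)$. Then
\[
\int_{B(y,\rho/8)}|\nabla R|^p\geq\Lambda\,\rho^{-3n}.
\]
\end{lemma}

\begin{proof}
The statement is scale invariant, so let $\rho=1$. If it fails, there are pointed manifolds $(M_i,g_i,y_i)$ which satisfy the hypotheses with $\epsilon=\epsilon_i\to0$, and for which the integral is less than $\Lambda$.

By \ref{not:reif}(c) and the curvature bound, there are harmonic coordinates centered at $y_i$ on balls of a fixed radius, contained in $B(y_i,1/8)$. In these coordinates the metrics $g_i$ are uniformly positive definite and are bounded in $W^{2,q}$ for every finite $q$; see \cite{A1} or \cite[Chapter 11]{Pe}. In particular the Christoffel symbols are bounded. The bound on $\int|\nabla R|^p$ therefore bounds the components of the Ricci tensor in $W^{1,p}$.

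In harmonic coordinates,
\[
g^{cd}\partial_c\partial_dg_{ab}=-2\Ric_{ab}+Q_{ab}(g,\partial g),
\]
with $Q$ quadratic in $\partial g$. Interior elliptic estimates bound $g_i$ in $W^{3,p}$ on a smaller ball. Since $p>n$, a subsequence converges there in $C^2$ to a metric $g$ of class $C^{2,\alpha}$, for some $\alpha>0$. The curvature of $g$ has norm one at the origin.

On the other hand $\epsilon_i\to0$, so a small $g$-ball about the origin is isometric, as a metric space, to a Euclidean ball. By \cite{CH}, this isometry is of class $C^3$. Hence $g$ is flat near the origin, a contradiction.
\end{proof}

The next proof combines the usual point-picking argument with a dyadic decomposition according to the curvature radius.

\begin{proposition}\label{prop:cover}
There is a constant $C_n$, depending only on $n$, such that for every $\Lambda>0$ and every $(\epsilon(n,\Lambda),4)$-Reifenberg manifold $M$,
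\[
I_0\leq\vol(M)+\frac{C_n}{\Lambda}\,I_1 .
\]
\end{proposition}

\begin{proof}
We may assume that $M$ is not flat. Put $\rho=|R|^{-1/2}\in(0,\infty]$ and
\[
r(x)=\min_{z\in M}\max\{d(x,z),\rho(z)\}.
\]
The function $r$ is positive and $1$-Lipschitz. Moreover $r\leq\rho$, and $|R|\leq r(x)^{-2}$ on $B(x,r(x))$.

Call a point $y$ \emph{good} if $\rho(y)\leq1$ and $\rho\geq\rho(y)/2$ on $B(y,\rho(y))$. Lemma \ref{lem:local} applies at a good point, with $\rho=\rho(y)$. At such a point we also have $\rho(y)/2\leq r(y)\leq\rho(y)$.

We first show:
\begin{equation}\label{eq:pick}
\begin{gathered}
\text{if $r(x)\leq1$, there is a good point $y$}\\
\text{with $d(x,y)\leq3r(x)$ and $\rho(y)\leq r(x)$.}
\end{gathered}
\end{equation}
Choose $z_0$ with $d(x,z_0)\leq r(x)$ and $\rho(z_0)\leq r(x)$. If $z_m$ is not good, choose $z_{m+1}\in B(z_m,\rho(z_m))$ with $\rho(z_{m+1})<\rho(z_m)/2$. Since $\rho$ has a positive lower bound on $M$, the process stops at a good point. The total distance traveled from $z_0$ is at most $2\rho(z_0)$. This proves \eqref{eq:pick}.

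For $j\geq0$ let $s_j=2^{-j}$. Among the good points with $s_j/2<\rho\leq s_j$, choose a maximal set $Y_j$ of points at mutual distance at least $s_j$. The balls $B(y,\rho(y)/8)$, $y\in Y_j$, are disjoint. Because $r$ is $1$-Lipschitz, they lie in the set $\{s_j/8<r<2s_j\}$. No point belongs to more than four of these sets, so Lemma \ref{lem:local} gives
\begin{equation}\label{eq:lower}
\Lambda\sum_{j\geq0}|Y_j|\,s_j^{-3n}\leq4I_1 .
\end{equation}

Now let $E_j=\{s_j/2<r\leq s_j\}$. In the rest of the proof, $C$ depends only on $n$. By \eqref{eq:pick} and the maximality of the sets $Y_i$, the set $E_j$ is covered by the balls $B(y,4s_j)$ with $y\in Y_i$ and $i\geq j$.

Choose a maximal set $X_j\subset E_j$ of points at mutual distance at least $s_j/2$. By \ref{not:reif}(d),
\[
|X_j|\leq C\sum_{i\geq j}|Y_i| .
\]
The balls $B(x,s_j/2)$, $x\in X_j$, cover $E_j$. On each of them $|R|\leq4s_j^{-2}$, so each has volume at most $Cs_j^n$ by Bishop's inequality. Hence
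\[
\int_{E_j}|R|^{2n}\leq C\,s_j^{-3n}\sum_{i\geq j}|Y_i| .
\]
We sum over $j$, using $\sum_{j\leq i}s_j^{-3n}\leq2s_i^{-3n}$ and \eqref{eq:lower}, and obtain
\[
\int_{\{r\leq1\}}|R|^{2n}\leq C\sum_{i\geq0}|Y_i|\,s_i^{-3n}\leq\frac{4C}{\Lambda}\,I_1 .
\]
On the set $\{r>1\}$ we have $|R|\leq1$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
A precompact family has uniformly bounded curvature and a uniform lower bound on the injectivity radius. By Rauch's theorem, given any $\epsilon>0$, its members are $(\epsilon,r_0)$-Reifenberg for a common $r_0$.

For the converse, let $C'$ be the constant of Proposition \ref{prop:heat} for $k=2n$. Put $\Lambda=2C_nC'$ and $\epsilon_n=\epsilon(n,\Lambda)$. These numbers depend only on $n$. Consider an isospectral family of $(\epsilon_n,r_0)$-Reifenberg manifolds. After rescaling all of them by the same factor, we may take $r_0=4$. Propositions \ref{prop:heat} and \ref{prop:cover} give
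\[
I_0\leq a_0+\tfrac12\bigl(|a_{2n}|+I_0\bigr).
\]
Thus $I_0$ is uniformly bounded on the family. By Proposition \ref{prop:heat}, so is $I_1$.

Suppose that $|R|$ attains its maximum $\rho^{-2}$ at $y$, and that $\rho\leq1$. Lemma \ref{lem:local} gives $\Lambda\rho^{-3n}\leq I_1$. Hence the curvature is uniformly bounded. By \ref{not:reif}(c), the injectivity radius is uniformly bounded below. Since the volume is fixed, the diameter is then uniformly bounded above.

Finally, fix $j\geq1$, and choose $k\geq j+3$ so large that $q=2k/(j+3)>n$. The integral $\int|R|^k$ is now uniformly bounded. Proposition \ref{prop:heat}, applied with this $k$, therefore bounds $\nabla^jR$ and $\nabla^{j+1}R$ in $L^q$. Normal coordinates on balls of a fixed radius are uniformly bi-Lipschitz. In these coordinates, Kato's inequality and Morrey's inequality, applied to the function $|\nabla^jR|$, bound $\sup|\nabla^jR|$.

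We have uniform bounds on the diameter, the injectivity radius and all derivatives of the curvature. The family is precompact by the Cheeger--Gromov compactness theorem \cite[Chapter 11]{Pe}.
\end{proof}

\begin{corollary}\label{cor:compact}
There are constants $L_n>1$ and $\delta_n>0$ such that an isospectral family of $n$-manifolds is precompact under either of the following hypotheses.

\textup{(i)} Every member is $L_n$-bi-Lipschitz homeomorphic to one fixed closed manifold with a continuous Riemannian metric.

\textup{(ii)} For some $r_0>0$, every member satisfies $\Ric\geq-\delta_nr_0^{-2}$ and $\vol B(x,r_0)\geq(1-\delta_n)\omega_nr_0^n$ for all $x$.

\noindent Moreover, let $M_i$ be isospectral $n$-manifolds and let $M$ be a Riemannian $n$-manifold. Suppose that $M_i\to M$ in the Lipschitz distance, or that $M_i\to M$ in the Gromov--Hausdorff distance with a uniform lower bound on the Ricci curvature. Then $M_i\to M$ smoothly.
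\end{corollary}

\begin{proof}
A closed manifold with a continuous metric is $(\epsilon_n/2,r_0)$-Reifenberg for some $r_0$. An $L$-bi-Lipschitz homeomorphism changes a ball of radius $r$ by $O((L-1)r)$ in the Gromov--Hausdorff distance. So Theorem A applies in case (i) if $L_n$ is close to $1$.

In case (ii), the Bishop--Gromov inequality gives an almost Euclidean lower volume bound at every radius $r\leq r_0$. If $\delta_n$ is small, \ref{not:reif}(b) shows that Theorem A applies.

For the last statement, (i) or (ii) holds for all large $i$. In the second case this follows from the convergence of the volumes of balls \cite{Co}, with $r_0$ chosen small. Every subsequence thus has a smoothly convergent subsequence. Its limit is also a Gromov--Hausdorff limit of the $M_i$, so it is isometric to $M$.
\end{proof}

\begin{remark}\label{rem:sharp}
The proof of Theorem A uses only that each heat invariant is bounded on the family. In that generality the Reifenberg condition cannot be dropped when $n\geq6$. Let $N$ be a closed hyperbolic $3$-manifold. As Patodi \cite{Pa} observed, $a_k(S^3\times N)=0$ for all $k\geq1$. Replace $N$ by finite covers of degree tending to infinity, and rescale the products to have volume one. The resulting manifolds have identical heat invariants and unbounded curvature. Taking products with a flat torus gives examples in higher dimensions. An unconditional compactness theorem in these dimensions would therefore have to use more of the spectrum than the heat invariants.
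\end{remark}

\section{Manifolds isospectral to a space form}

\begin{background}
Let $\sn_\kappa$ be the solution of $y''+\kappa y=0$ with $y(0)=0$ and $y'(0)=1$. Then
\[
v_\kappa(T)=n\omega_n\int_0^T\sn_\kappa^{n-1}(s)\,ds
\]
is the volume of a ball of radius $T$ in the simply connected space form of curvature $\kappa$. We recall two standard facts.

(a) Suppose that $M$ is isospectral to a manifold of constant curvature $\kappa$ and that $\Ric_M=(n-1)\kappa$. By \eqref{eq:low}, the mean value of $|R|^2$ is $2n(n-1)\kappa^2$. This forces $M$ to have constant curvature $\kappa$.

(b) Let $(M_0,g_0)$ be a round sphere, a flat manifold or a hyperbolic manifold. Then $g_0$ has a $C^\infty$ neighborhood in which every metric isospectral to $g_0$ is isometric to $g_0$. The three cases are due to Tanno \cite{T2}, Kuwabara \cite{K} and Sharafutdinov \cite{Sh}, respectively.
\end{background}

The proof of the next theorem combines finite propagation speed, as used in \cite{CGT}, with a Cauchy--Schwarz argument of the kind familiar from extremal problems for functions of prescribed support.

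\begin{theorem}\label{thm:volume}
Let $M$ be isospectral to a manifold $M_0$ of constant curvature $\kappa$. If $T$ is less than the injectivity radius of $M_0$, then
\[
\frac1{\vol(M)}\int_M\vol B(x,T)\,dx\ \geq\ v_\kappa(T).
\]
\end{theorem}

\begin{proof}
For $\lambda\in\mathbf C$, let $\varphi_\lambda$ be the regular solution on $[0,T]$ of
\[
\varphi''+(n-1)\frac{\sn_\kappa'}{\sn_\kappa}\,\varphi'+\lambda\varphi=0,\qquad\varphi(0)=1,
\]
and define the entire function
\[
F(\lambda)=n\omega_n\int_0^T\varphi_\lambda(s)\,\sn_\kappa^{n-1}(s)\,ds .
\]
Write $V=\vol(M)=\vol(M_0)$ and $v=v_\kappa(T)$. Note that $F(0)=v$.

Let $f$ be an eigenfunction on $M_0$ with eigenvalue $\lambda$. Its mean over the sphere of radius $s\leq T$ about $x$ is $\varphi_\lambda(s)f(x)$. Hence $F(\Delta_{M_0})$ is the operator whose kernel is the characteristic function of $\{d\leq T\}$. Its Hilbert--Schmidt norm therefore satisfies
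\[
\sum_jF(\lambda_j)^2=Vv .
\]
Since $M$ has the same eigenvalues, $F(\Delta_M)$ is also Hilbert--Schmidt. Applying it to the constant function, we see that its kernel $W$ satisfies
\begin{equation}\label{eq:W}
\iint W^2=Vv,\qquad\iint W=F(0)\,V=Vv .
\end{equation}

We claim that $W$ is supported in $\{d\leq T\}$. Let $z\neq0$, let $\varphi=\varphi_{z^2}$, and put $e=|z|^2|\varphi|^2+|\varphi'|^2$. The function $\sn_\kappa'/\sn_\kappa$ is bounded below on $(0,T]$, and $\bigl||z|^2-z^2\bigr|=2|z|\,|\operatorname{Im}z|$. The differential equation therefore gives
\[
e'\leq\bigl(2|\operatorname{Im}z|+C\bigr)e,
\]
with $C$ independent of $z$. As $e(0)=|z|^2$, it follows that
\[
|F(z^2)|\leq C'\exp\bigl(T|\operatorname{Im}z|\bigr).
\]
By the Paley--Wiener--Schwartz theorem, $F(z^2)=\langle\mu,\cos tz\rangle$ for a distribution $\mu$ in the variable $t$, supported in $[-T,T]$. Thus
\[
F(\Delta_M)=\bigl\langle\mu,\cos t\sqrt{\Delta_M}\bigr\rangle,
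\]
and the claim follows from finite propagation speed.

By \eqref{eq:W} and the Cauchy--Schwarz inequality,
\[
(Vv)^2\leq Vv\cdot\vol\{(x,y):d(x,y)\leq T\}.
\]
Distance spheres have measure zero, so this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem B]
(i) If the statement fails, there are manifolds $M_i$, isospectral but not isometric to $M_0$, which converge to $M_0$ in the Lipschitz distance. By Corollary \ref{cor:compact} they converge smoothly. This contradicts 3.1(b).

(ii) If the statement fails, there are manifolds $M_i$ isospectral to $M_0$, none of constant curvature $\kappa$, with $\Ric\geq(n-1)\kappa_i$ and $\kappa_i\nearrow\kappa$. We verify hypothesis (ii) of Corollary \ref{cor:compact} for all large $i$.

First, the diameters are uniformly bounded. Indeed, if the diameter of $M_i$ is at least $2j$, then $M_i$ contains $j+1$ disjoint balls of radius one. Cheng's comparison theorem \cite{Ch} then bounds $\lambda_j$ by a constant independent of $i$ and $j$. But $\lambda_j$ is independent of $i$ and tends to infinity with $j$. Since the volume is fixed, the Bishop--Gromov inequality now shows that for each $\sigma>0$ the balls of radius $\sigma$ in the $M_i$ have volume bounded below by a positive constant.

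Fix a small $T>0$, and put
\[
u_i(x)=v_{\kappa_i}(T)-\vol B(x,T).
\]
Bishop's inequality gives $u_i\geq0$, while Theorem \ref{thm:volume} gives
\[
\int_{M_i}u_i\leq\vol(M_0)\bigl(v_{\kappa_i}(T)-v_\kappa(T)\bigr)\longrightarrow0 .
\]
Hence, for fixed $\sigma>0$ and large $i$, every ball of radius $\sigma$ in $M_i$ contains a point at which $u_i\leq\sigma$. Consequently
\[
\vol B(x,T+\sigma)\geq v_\kappa(T)-\sigma\qquad\text{for all }x\in M_i .
\]
Choose $T$ small, and then $\sigma$ small in terms of $T$. Then Corollary \ref{cor:compact}(ii) applies with $r_0=T+\sigma$.

A subsequence of the $M_i$ therefore converges smoothly to a manifold $M_\infty$. It is isospectral to $M_0$ and satisfies $\Ric\geq(n-1)\kappa$. By \eqref{eq:low} its mean scalar curvature is $n(n-1)\kappa$, so $\Ric=(n-1)\kappa$. By 3.1(a), $M_\infty$ has constant curvature $\kappa$. If $\kappa>0$, then $M_\infty$ has the volume of the sphere and so is the sphere. In every case 3.1(b) applies to $M_\infty$. Thus $M_i$ is isometric to $M_\infty$ for large $i$ in the subsequence, a contradiction.
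\end{proof}

\begin{corollary}\label{cor:mean}
Let $M$ be isospectral to the unit sphere $S^n$, for any $n\geq2$. Then the mean distance between two points of $M$ is at most $\pi/2$, and equality holds only if $M$ is isometric to $S^n$.
\end{corollary}

\begin{proof}
Let $P_M(T)$ be the proportion of pairs of points at distance greater than $T$. The mean distance is $\int_0^\infty P_M(T)\,dT$. Theorem \ref{thm:volume} gives $P_M(T)\leq P_{S^n}(T)$ for $T<\pi$, and hence for all $T$ by monotonicity. The mean distance on $S^n$ is $\pi/2$, so the inequality follows.

If equality holds, then $P_M=P_{S^n}$. Compare the terms of order $T^{n+4}$ in the expansion of the average volume of small balls \cite{Gr}. They show that
\[
\int\bigl(-3|R|^2+8|\Ric|^2+5S^2\bigr)
\]
has the same value on $M$ as on $S^n$. Adding $540\,a_2$, we find that the same is true of $\int(5|\Ric|^2+\frac{25}2S^2)$. The volume and the total scalar curvature also agree. Since $|\Ric|^2\geq S^2/n$, the equality case of the Cauchy--Schwarz inequality gives $\Ric=n-1$. By 3.1(a), $M$ has constant curvature one. Having the volume of $S^n$, it is isometric to $S^n$.
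\end{proof}

\end{document}
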